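\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\mysection}[1]{\bigskip\par\refstepcounter{section}{\bf\thesection.~#1}\ }
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\bP{\mathbf P}\def\bE{\mathbf E}
\def\fS{\mathfrak S}\def\cF{\mathcal F}\def\cC{\mathcal C}\def\cW{\mathcal W}\def\cT{\mathcal T}
\def\w{\omega}\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}\def\card{\operatorname{card}}

\title{\normalsize\bf THE LAW OF LARGE NUMBERS AND THE ZERO-ONE LAW FOR\\
RANDOM WALKS IN A MIXING RANDOM ENVIRONMENT,\\ WITHOUT TRANSIENCE CONDITIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
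\maketitle

\begin{quote}\footnotesize
We prove that a uniformly elliptic, finite range random walk in a Dobrushin--Shlosman mixing Gibbs environment on $\Z^d$ always has a deterministic limiting velocity. This removes Kalikow's condition from Rassoul-Agha's law of large numbers, in every dimension and for every exponential mixing rate. Whenever the velocity is not zero, the environment seen from the particle has an invariant law that is equivalent to the original law on half-spaces. We also prove the directional zero-one law for these walks. In dimensions three and higher, it was previously available for nearest-neighbor walks in i.i.d.\ or finitely dependent environments.
\end{quote}

\mysection{Introduction.}
The first question about a random walk in a random environment is whether it has a deterministic velocity. For dependent environments, positive answers have usually required a hypothesis that pushes the walk in some direction. The purpose of this work is to show that, for exponentially mixing environments, no such hypothesis is needed.

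Fix integers $d,M\ge1$ and a number $\kappa>0$. An environment is a stochastic matrix $\w=(\pi_{xy})_{x,y\in\Z^d}$ such that
\begin{equation}\label{ell}
\pi_{xy}=0\ \text{ if }|x-y|>M,\qquad \pi_{xy}\ge\kappa\ \text{ if }|x-y|=1.
\end{equation}
Environments form a compact space $\Omega$, on which $\Z^d$ acts by the shifts $T^x$. We write $\w_x=(\pi_{x,x+y})_y$ and $\fS_A=\sigma(\w_x:x\in A)$, and we let $\P$ be a shift-invariant probability measure on $\Omega$. The quenched law $P_x^\w$ is the law of the Markov chain $(X_n)$ with matrix $\w$, started at $x$. The annealed law is $P_x=\int P_x^\w\,d\P$, and the same symbol denotes the joint law of $\w$ and $X$. For a unit vector $\ell\in\R^d$, put $A_\ell=\{X_n\cdot\ell\to\infty\}$.

For i.i.d.\ environments, Sznitman and Zerner \cite{SZ} proved the law of large numbers under Kalikow's drift condition \cite{K}. Rassoul-Agha \cite{RA1} extended this to Gibbs environments that satisfy the Dobrushin--Shlosman condition. Related results are due to Comets and Zeitouni \cite{CZ}, and to Guerra \cite{Gue}, who works under Sznitman's condition $(T)$. Without a transience hypothesis, Rassoul-Agha \cite{RA2} showed that the velocity takes at most two values, and that it is deterministic if the zero-one law $P_0(A_\ell)\in\{0,1\}$ holds. Guo \cite{Guo}, extending Berger \cite{B}, showed that at most one of the two values is non-zero when $d\ge5$.

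In the i.i.d.\ case with $d=2$, the zero-one law was proved by Zerner and Merkl \cite{ZM}, and by Slonim \cite{Sl} for bounded jumps. For nearest-neighbor walks with $d\ge3$, it was recently proved by OpenAI, first for i.i.d.\ environments \cite{O1} and then for finitely dependent ones \cite{O2}. Some quantitative mixing is necessary: Bramson, Zeitouni and Zerner \cite{BZZ} constructed a uniformly elliptic, polynomially mixing environment in which the walk can escape linearly in either of two opposite directions.

We prove the following. {\it If $\P$ is a Dobrushin--Shlosman Gibbs field, or is finitely dependent, then $X_n/n$ converges $P_0$-a.s.\ to a constant, and $P_0(A_\ell)\in\{0,1\}$ for every $\ell$.} The full statements are Theorems \ref{lln} and \ref{zeroone}. To our knowledge, both conclusions are new for Gibbs fields in every dimension $d\ge2$.

Several ideas come from \cite{O1,O2}. These are: starting a descending path at the endpoint of an independent ascending one; handling their first contact through the posterior probabilities of that endpoint; using the entropy of displacements; and splicing paths at a tilted record. Those papers rely on the exact factorization of the weights of two paths that avoid each other. This fails in a mixing environment. Two paths can run side by side at distance $m$ and accumulate an interaction of order $e^{-\gamma m}$ per site. Ellipticity only offers a probability $\kappa^m$ of crossing the gap, and this can be much smaller.

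Our main new ingredient is that, if two opposite asymptotic directions are possible, then the walk can cross a gap of width $m$, in any direction, with probability $e^{-o(m)}$. A path therefore meets a given set before it has interacted much with it. We also organize the contact argument differently, so that it needs no regeneration structure.

The paper is arranged as follows. Section \ref{s:mix} states the mixing conditions. Section \ref{s:cone} treats walks that can stay in a cone, and shows that all other walks have velocity zero. Section \ref{s:cost} studies the cost of crossing a gap, and Section \ref{s:dec} deduces the bound on the interaction. Section \ref{s:opp} excludes opposite asymptotic directions. The law of large numbers is proved in Section \ref{s:lln}, and the zero-one law in Section \ref{s:01}. The appendix verifies the mixing conditions for Gibbs fields.

\mysection{The mixing conditions.}\label{s:mix}
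Given constants $C_0,\gamma,r>0$, define the interaction of two sets $A,B\subset\Z^d$ by
$$I(A,B)=C_0\sum_{x\in A,\,y\in B}e^{-\gamma|x-y|}.$$
Subsets of $\R^d$ are identified with their lattice points where needed. The following condition is assumed in Sections \ref{s:cone}--\ref{s:01}.

\medskip\noindent{\bf(M)} If $\dist(A,B)>r$, and $F,G\ge0$ are bounded and measurable for $\fS_A$ and $\fS_B$ respectively, then
$$e^{-I(A,B)}\,\E F\,\E G\le\E(FG)\le e^{I(A,B)}\,\E F\,\E G .$$

Condition (M) implies that $\P$ is ergodic. In Section \ref{s:01} only, we also use a concentration property.

\medskip\noindent{\bf(C)} If $A,B$ are finite, $m=\dist(A,B)>r$, $0\le F\le1$ is $\fS_B$-measurable, and $\delta>0$, then
$$\P\big(\E(F\,|\,\fS_A)>\E F+\delta\big)\le3\card(A)\exp(-\delta e^{\gamma m}).$$

Both conditions are trivial if $\P$ is finitely dependent, that is, if $\fS_A$ and $\fS_B$ are independent whenever $\dist(A,B)>r$.

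The Gibbs environments of \cite{RA1} are the following. Let $(Q_V^\w)$ be the Gibbs specification of a bounded, shift-invariant interaction of finite range, relative to a single-site reference measure. Let $Q^\w_{V,\Lambda}$ be the marginal of $Q_V^\w$ on $\Lambda\subset V$. The Dobrushin--Shlosman condition \cite{DS} requires constants $G,g>0$ such that
\begin{equation}\label{DS}
\|Q^\w_{V,\Lambda}-Q^{\bar\w}_{V,\Lambda}\|_{\rm TV}\le Ge^{-g\dist(y,\Lambda)}
\end{equation}
for all finite $\Lambda\subset V$ and all $\w,\bar\w$ that differ only at one site $y\notin V$. We call the corresponding Gibbs measure a Dobrushin--Shlosman field. High-temperature Gibbs fields are examples. The next result is proved in the appendix.

\begin{proposition}\label{gibbs}
A Dobrushin--Shlosman field satisfies {\rm(M)} and {\rm(C)} for some $C_0,\gamma,r$.
\end{proposition}

We need some notation. For a path $w=(x_0,\dots,x_n)$, put
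$$[w]=\{x_0,\dots,x_{n-1}\},\qquad\pi_w=\prod_{i<n}\pi_{x_ix_{i+1}},\qquad W(w)=\E\pi_w .$$
Then $\pi_w$ is $\fS_{[w]}$-measurable. In a concatenation $ww'$, the path $w'$ is translated to start at the end of $w$. For a set $E$ of paths, $wE=\{ww':w'\in E\}$. We write $X[0,t]=(X_0,\dots,X_t)$, $\cF_t=\sigma(X[0,t])$ and $\vartheta^tX=(X_{t+n}-X_t)_{n\ge0}$. An event $E$ is {\it invariant} if $\vartheta^{-1}E=E$. Constants $c,C$ may change from line to line.

To {\it force} $k$ steps is to require the walk to follow a given nearest-neighbor path of length $k$. This has probability at least $\kappa^k$ in every environment. Forcing steps at successive visits to a slab shows that, almost surely,
\begin{equation}\label{sup}
\sup_nX_n\cdot\ell<\infty\quad\Longrightarrow\quad X_n\cdot\ell\to-\infty .
\end{equation}

\mysection{Walks that stay in a cone.}\label{s:cone}
Fix a unit vector $\ell$ and a lattice unit vector $e$ with $e\cdot\ell\ge d^{-1/2}$. Let $T_j=\inf\{n:X_n\cdot\ell\ge j\}$ and
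$$B_\ell=\Big\{|X_n|\to\infty,\ \liminf_n\frac{X_n\cdot\ell}{|X_n|}>0\Big\}\subset A_\ell .$$
For $a>\sqrt d$, let $\cC=\{x:|x|\le a\,x\cdot\ell\}$ and $G=\{X_n\in\cC\text{ for all }n\}$.

If $E\subset B_\ell$ is invariant and $P_0(E)>0$, then $P_0(E\cap G)>0$ for all large $a$. Indeed, for some $a$ and $k$ there is positive probability that $E$ holds and $ke+X_n\in\cC$ for all $n$. One then forces $k$ initial steps $e$.

Fix an integer $L$ with $L\,e\cdot\ell>r$. A path from $0$ is {\it ready} if it consists of a path $w^-$ whose endpoint maximizes $x\cdot\ell$ along $w^-$, followed by $L$ steps $e$. The interaction of $\cC$ with $\{x\cdot\ell<-r\}$ is finite, and $\kappa^L\pi_{w^-}\le\pi_w\le\pi_{w^-}$. So (M) gives, for ready $w$ and measurable $E\subset G$,
\begin{equation}\label{restart}
C^{-1}W(w)P_0(E)\le P_0(wE)\le C\,W(w)P_0(E).
\end{equation}
In the same way, $W(ww')\ge C^{-1}W(w)W(w')$ for every finite path $w'$ from $0$ in $\cC$. The use of forced steps and cones goes back to \cite{CZ}.

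\begin{lemma}\label{trivial}
If $E\subset B_\ell$ is invariant and $P_0(E)>0$, then $E$ holds a.s.\ on $\{\sup_nX_n\cdot\ell=\infty\}$.
\end{lemma}

\begin{proof}
By \eqref{restart}, $P_0(E|\cF_{T_j})\ge C^{-1}\kappa^LP_0(E\cap G)>0$ on $\{T_j<\infty\}$. Apply L\'evy's zero-one law.
\end{proof}

Suppose now that $P_0(G)>0$, and let $\nu=P_0(\,\cdot\,|G)$. Call $t$ a {\it cut} if $X[0,t]$ is ready and $\vartheta^tX\in G$. By \eqref{sup} and the argument just given, there are infinitely many cuts, $\nu$-a.s. Let $t_0=0$, let $t_{k+1}$ be the first cut in $[t_k+L,\infty)$, and put $\Theta X=\vartheta^{t_1}X$. Then $\Theta^kX=\vartheta^{t_k}X$.

Let $\cW_k$ be the set of possible values of $X[0,t_k]$ on $G$. Since $\cC+\cC\subset\cC$, the cuts before a given cut are determined by the path up to that cut. Hence $\{X\in G:X[0,t_k]=w\}=wG$ for $w\in\cW_k$. By \eqref{restart}, uniformly in $k$ and $w\in\cW_k$,
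\begin{equation}\label{quasi}
C^{-1}\nu(wG)\nu(E)\le\nu(wE)\le C\,\nu(wG)\nu(E),\qquad E\subset G.
\end{equation}
Summing over $w$ gives $C^{-1}\nu\le\nu\circ\Theta^{-k}\le C\nu$. A weak$^*$ limit point in $L^\infty(\nu)$ of the Ces\`aro means of these densities defines a $\Theta$-invariant probability $\bar\nu$ with $C^{-1}\nu\le\bar\nu\le C\nu$. It is ergodic: if $E$ is $\Theta$-invariant, then \eqref{quasi} and martingale convergence give $1_E\ge C^{-1}\nu(E)$ a.s.

The next two results form a conditional law of large numbers, of the kind proved in \cite{Z2,RA2,Guo}. See also \cite{Si} for the asymptotic direction in the i.i.d.\ case. We need them under (M) alone.

\begin{proposition}\label{direction}
If $P_0(B_\ell)>0$, there are a unit vector $u$ with $u\cdot\ell>0$ and a vector $v\in[0,\infty)u$ with the following properties. Almost surely $|X_n|\to\infty$. On $B_\ell$, $X_n/|X_n|\to u$ and $X_n/n\to v$ a.s. Off $B_\ell$, $X_n/|X_n|\to-u$ a.s.
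\end{proposition}

\begin{proof}
Take $a$ with $P_0(G)>0$. By \eqref{restart}, $\nu(T_j+L\text{ is a cut})\ge c$ for all $j$. The times $T_j$, $j\in M\mathbb N$, are distinct, and each cut lies in some $[t_k,t_k+L)$. So
$$n^{-1}\card\{k:X_{t_k}\cdot\ell\le n\}$$
has $\bar\nu$-mean bounded away from $0$. This ratio is bounded. If $\bar\nu(X_{t_1}\cdot\ell)$ were infinite, it would tend to $0$ by the ergodic theorem. Thus $\bar\nu(X_{t_1}\cdot\ell)<\infty$.

Since $\max_{n\le t_1}|X_n|\le aX_{t_1}\cdot\ell$, the ergodic theorem shows that the invariant event $E=\{|X_n|\to\infty,\ X_n/|X_n|\to u,\ X_n/n\to v\}$ has $\bar\nu$-probability one, where
\begin{equation}\label{uv}
u=\bar\nu(X_{t_1})/|\bar\nu(X_{t_1})|,\qquad v=\bar\nu(X_{t_1})/\bar\nu(t_1),
\end{equation}
and $v=0$ if $\bar\nu(t_1)=\infty$.

If $\ell'\cdot u>0$, then $E\subset B_{\ell'}$. By Lemma \ref{trivial} and \eqref{sup}, $X_n\cdot\ell'\to-\infty$ a.s.\ off $E$. Using a countable dense set of such $\ell'$, we get $X_n/|X_n|\to-u$ a.s.\ off $E$. In particular $E=B_\ell$ up to a null set.
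\end{proof}

\begin{lemma}\label{zerospeed}
If $P_0(B_\ell)=0$, then $\limsup_nX_n\cdot\ell/n\le0$ a.s.
\end{lemma}

\begin{proof}
For integers $b,n\ge1$, let $G_{b,n}=\{X_k\cdot\ell\ge k/b-b\text{ for all }k\le n\}$ and $E_j=\{T_j<\infty,\ \vartheta^{T_j}X\in G_{b,n}\}$. From a time $k_0=k_0(b)$ until time $n$, a path in $G_{b,n}$ lies in
$$\{x:\ x\cdot\ell>r,\ x\cdot\ell\ge|x|/(bM)-b\}.$$
This set has finite interaction with $\{x\cdot\ell\le0\}$. Sum over the position after $k_0$ steps and use (M). For $n\ge k_0$ this gives
$$P_0(E_j|\cF_{T_j})\le C_b\sum_{|y|\le Mk_0}P_y\big(X_k\cdot\ell\ge k/b-b\text{ for all }k\le n-k_0\big)=:\eps_{b,n}.$$
Since $P_0(B_\ell)=0$, we have $\eps_{b,n}\to0$ as $n\to\infty$. Also $E_j\in\cF_{T_{j+M(n+1)}}$. Apply the strong law for bounded martingale differences on each residue class modulo $M(n+1)$. Almost surely, for all $b$ and $n\ge k_0$, the set of $j$ for which $E_j$ occurs has upper density at most $\eps_{b,n}$.

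Now take a path with $\limsup X_n\cdot\ell/n>0$, so that $\liminf T_N/N<\infty$. Put $g_j=T_{j+1}-T_j$. Along a subsequence of $N$, the empirical laws of the sequences $(g_{j+i})_{i\ge0}$, $j<N$, converge to a stationary law with finite mean. By the ergodic theorem for that law, there is an integer $K$ such that, for every $n$, the set of $j$ satisfying
$$g_j+\dots+g_{j+i}\le K(i+1)\quad\text{and}\quad Mg_{j+i}\le K+i/2\qquad\text{for all }i\le M(n+1)$$
has upper density at least $1/2$. Take such a $j$ and $k\le n$, and choose $i$ with $T_{j+i}\le T_j+k<T_{j+i+1}$. Then $i\le M(n+1)$, and
$$(X_{T_j+k}-X_{T_j})\cdot\ell\ge i-M-Mg_{j+i}\ge\frac k{2K}-K-M-1 .$$
So $E_j$ occurs with $b=2K+M+1$. By the first paragraph, such paths form a null set.
\end{proof}

\mysection{The cost of a displacement.}\label{s:cost}
For $x\in\R^d$ and $\eta,t>0$, let $\cT(x,\eta,t)$ be the event that the walk comes within distance $\eta t$ of $tx$ before leaving the $\eta t$-neighborhood of the segment $[0,tx]$. Its quenched probability depends only on the environment in this tube. Define
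$$\beta(x)=\sup_{\eta>0}\ \limsup_{t\to\infty}\ -\frac1t\log P_0(\cT(x,\eta,t)).$$
This is an annealed, localized relative of the Lyapunov exponents of \cite{Z1}. It is positively homogeneous, and forcing gives $0\le\beta(x)\le C|x|$.

\begin{lemma}\label{convex}
The function $\beta$ is convex.
\end{lemma}

\begin{proof}
We show that $\beta(x+y)\le\beta(x)+\beta(y)$. For linearly dependent $x,y$, this follows from homogeneity and $\beta\ge0$.

Otherwise, fix $\eta>0$. Consider the broken line made of $2k$ segments equal alternately to $tx/k$ and $ty/k$. It has no self-intersections, and for a large fixed $k$ it lies within $\eta t/2$ of $[0,t(x+y)]$. Remove a small fraction $\delta$ from both ends of each segment. For $\eta'\le\delta$ small enough, the tubes of relative width $\eta'$ around the shortened segments are at mutual distances at least $ct$.

Require the walk to cross these tubes in turn, and join the crossings by forcing at most $C\delta t+O(1)$ steps in total. By (M), the expectation of the product of the $2k$ crossing probabilities factorizes up to $1+o(1)$. Hence
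$$-\log P_0(\cT(x+y,\eta,t))\le t\big(\beta(x)+\beta(y)+C\delta+o(1)\big),$$
and we let $\delta\to0$.
\end{proof}

We will bound $\beta$ by repeating finite paths. Let $\rho$ be a probability measure on a finite set $F$ of paths from $0$, and let $x$ be the mean endpoint. Suppose that, for all $n$ and all $S\subset F^n$,
\begin{equation}\label{repeat}
P_0\big(X\text{ begins with }w_1\cdots w_n\text{ for some }(w_i)\in S\big)\ge c\,\alpha^n\rho^{\otimes n}(S).
\end{equation}
Then $\beta(x)\le\log(1/\alpha)$. Indeed, by the strong law, the concatenation of $\lfloor t\rfloor$ independent samples from $\rho$ realizes $\cT(x,\eta,t)$ with probability tending to one.

\begin{proposition}\label{free}
Let $d\ge2$. If $P_0(B_{e_1})>0$ and $P_0(B_{-e_1})>0$, then $\beta\equiv0$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{convex}, there is $\theta\ne0$ with $\beta(x)\ge\theta\cdot x$ for all $x$. By Proposition \ref{direction}, the asymptotic directions on $B_{e_1}$ and $B_{-e_1}$ are $u$ and $-u$. After a reflection we may assume $\theta\cdot u\ge0$. Use the construction of Section \ref{s:cone} with $\ell=e=e_1$, and with $a$ so large that $u$ is interior to $\cC$. Put
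$$Y=\sup_{k\ge0}\theta\cdot X_{t_k}\ge0 .$$

We first show that $Y$ is integrable. Let $s>0$ with $\nu(Y>s)>0$. Consider the paths $X[0,t_k]$, where $k$ is the first index with $\theta\cdot X_{t_k}>s$. Choose a finite set $F$ of them with $\sum_{w\in F}\nu(wG)\ge\nu(Y>s)/2$, and let $\rho(w)$ be proportional to $\nu(wG)$. The events $w_1\cdots w_nG$, for $(w_i)\in F^n$, are disjoint. So \eqref{quasi} gives \eqref{repeat} with $\alpha=\nu(Y>s)/(2C)$. The mean endpoint $x$ satisfies $s<\theta\cdot x\le\beta(x)\le\log(1/\alpha)$. Therefore $\nu(Y>s)\le2Ce^{-s}$.

Next, $Y\ge\theta\cdot X_{t_1}+Y\circ\Theta$. Integrate against $\bar\nu$ and use \eqref{uv}. It follows that $\theta\cdot u=0$ and that the inequality is a.s.\ an equality. Iterating,
\begin{equation}\label{cob}
Y\circ\Theta^k=Y-\theta\cdot X_{t_k}\ge-\theta\cdot X_{t_k}\qquad\nu\text{-a.s., for all }k.
\end{equation}

Since $u$ is interior to $\cC$ and $\theta\cdot u=0$, for each $s$ there is a lattice point $y\in\cC$, off the $e_1$-axis, with $\theta\cdot(y+Le_1)\le-s$. Let $w$ be a nearest-neighbor path that climbs the axis to height $y\cdot e_1$, goes to $y$ by a shortest route, and makes $L$ steps $e_1$. Then $w\in\cW_k$ for some $k$, and $\nu(wG)>0$. By \eqref{cob}, $\nu(w(G\cap\{Y<s\}))=0$. By \eqref{quasi}, $\nu(Y<s)=0$. As $s$ is arbitrary, this contradicts the integrability of $Y$.
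\end{proof}

\mysection{Decoupling a path from a set.}\label{s:dec}
Call a family $\mathcal A$ of nonempty subsets of $\Z^d$ {\it accessible} if there are a compact convex set $K$ containing the unit ball and a subset $K_0\subset K$ such that:
\begin{itemize}
\item[(a)] for each $y\in K$ there is $y'\in K_0$ with $\beta(y'-y)\le\gamma/5$;
\item[(b)] if $A\in\mathcal A$, $a\in A$ and $m\ge1$, then each point of $a+mK_0$ is within $\sqrt d$ of $A$.
\end{itemize}
If $\beta\equiv0$, the family of all nonempty sets is accessible: take the unit ball for $K$, and $K_0=\{0\}$. A second example appears in Section \ref{s:01}.

\begin{lemma}\label{decouple}
Let $\mathcal A$ be accessible and $\lambda>0$. For every large enough integer $m_0>r$ and every $A\in\mathcal A$, the time $\sigma=\inf\{t:\dist(X_t,A)\le m_0\}$ satisfies
$$E_0\exp\big(\lambda\,I(\{X_t:t<\sigma\},A)\big)\le2 .$$
\end{lemma}

\begin{proof}
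We claim that there is a constant $b$, with $K\subset B(0,b)$, such that the following holds for all large $m$, uniformly in $A\in\mathcal A$ and $a\in A$. Given the path up to its first visit to $a+mK$, the walk hits $A$ before leaving the ball $B(a,bm)$ with probability at least
$$p_m=e^{-\gamma m/4}.$$

To prove this, fix a small $\eps>0$ and a finite $\eps$-net of $K$. Let $y$ be the site of the first visit, let $z$ be a point of the net within $\eps$ of $(y-a)/m$, and let $z'\in K_0$ be given by (a). Force the walk to a lattice point nearest to $a+(1-2\eps)mz$. From there, require the translate of $\cT(z'-z,\eps/2,(1-2\eps)m)$. Finally, force the walk to $A$, using (b). At most $C\eps m$ steps are forced, with $C$ depending only on $K$ and $d$.

For large $m$ the tube lies in $a+(1-\eps)mK$. By convexity, it is at distance at least $\eps m$ from the complement of $a+mK$, which contains all the sites used earlier. Its interaction with those sites is thus at most $1$ for large $m$. By (M), the conditional probability is at least $e^{-1}\kappa^{C\eps m}e^{-(\gamma/5+o(1))m}$. For small $\eps$ this proves the claim.

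For each large $m$ we now run a sequence of trials. A trial starts when no trial is running and the walk visits some set $a+mK$, $a\in A$, for the first time. Ties between points $a$ are broken by a fixed rule. The trial ends with success when the walk hits $A$, and with failure when it leaves $B(a,bm)$. A new trial may start at that same time.

Let $N_m$ count the trials up to and including the first success, or all the trials if none succeeds. Then $P_0(N_m>k)\le(1-p_m)^k$. So $p_mN_m$ is stochastically dominated by one plus a standard exponential variable, and
\begin{equation}\label{geom}
E_0e^{p_mN_m/4}\le\tfrac43e^{1/4}\le2 .
\end{equation}

At most $Cm^d$ of the sets $a+mK$ are entered during one trial. Hence at most $Cm^dN_m$ points of $A$ lie within distance $m$ of $\{X_t:t<\sigma\}$. None lies within distance $m_0$. A point at distance in $(m-1,m]$ contributes at most $Ce^{-\gamma m/2}$ to the interaction. Therefore
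$$\lambda\,I(\{X_t:t<\sigma\},A)\le\sum_{m>m_0}c_m\,\frac{p_mN_m}4,\qquad c_m=C\lambda m^de^{-\gamma m/4}.$$
For large $m_0$ we have $\sum_{m>m_0}c_m\le1$. The lemma follows from \eqref{geom} and the convexity of the exponential.
\end{proof}

\mysection{Opposite directions cannot coexist.}\label{s:opp}
This section contains the central step.

\begin{proposition}\label{cone01}
For every $\ell$, $P_0(B_\ell)\in\{0,1\}$.
\end{proposition}

\begin{proof}
The case $d=1$ is classical. Suppose $P_0(X_n\to\infty)>0$, and put $f(x)=P_x^\w(X_n\not\to\infty)$. By ellipticity and ergodicity, $f(0)<1$ a.s. On $\{X_n\to\infty\}$ we have $f(X_n)\to0$, and $f(x)\le\kappa^{-M}f(X_n)$ when $|x-X_n|\le M$. So $f(x)\to0$ as $x\to\infty$, $\P$-a.s. By stationarity $f\equiv0$.

Let $d\ge2$, and suppose that $0<P_0(B_\ell)<1$. By Proposition \ref{direction}, we can relabel the axes so that $P_0(B_{e_1})>0$ and $P_0(B_{-e_1})>0$. By Proposition \ref{free}, Lemma \ref{decouple} applies to all nonempty sets. Call $h(x)=x\cdot e_1$ the height of $x$. Use the notation of Section \ref{s:cone} with $\ell=e=e_1$ and $P_0(G)>0$, and put
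$$p=P_0(h(X_n)\le0\text{ for all }n)>0,\qquad\tau^-=\inf\{n:h(X_n)<0\}.$$
We will construct a measure of mass at least $p$ on pairs of paths, and then show that its mass is less than $p$.

\medskip
$\bullet$ {\it Blocks.} A block of height $n>L+M$ is the following random path. It makes one step $\pm e_2$, with an independent fair sign, and then $L$ steps $e_1$. It continues with an annealed walk, stopped when it has gained height at least $n-L-M$, and conditioned to stay in its cone $\cC$ until then. It finishes with the steps $e_1$, between $1$ and $M$ of them, that bring it to height $n$.

All its sites but the last have height in $[0,n)$, and its endpoint has norm at most $Cn$. The conditioning event has probability at least $P_0(G)$. By the remark after \eqref{restart}, there is $C_1\ge1$, independent of $n$, such that
\begin{equation}\label{block}
W(w)\,\bP(\text{block}=w')\le C_1W(ww')
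\end{equation}
whenever the endpoint of $w$ has maximal height along $w$.

\medskip
$\bullet$ {\it Scales.} Fix an integer $R>\max(L+M,100C_1)$. Put
$$b_i=P_0\big(\tau^-<\infty,\ \max_{t\le\tau^-}h(X_t)=i\big),\qquad\eps_j=\frac1j+\sum_{i>R^j}b_i .$$
Then $\eps_j\to0$. Let $N_j$ minimize
$$\sum_{R^j<i\le N}b_i-\eps_j(N-R^j)R^{-j}$$
over the integers $N\in[R^j,3R^j]$. This function is less than $-\eps_j$ at $3R^j$, and at least $-\eps_j$ on $[R^j,2R^j]$. So $2R^j<N_j\le3R^j$, and
\begin{equation}\label{sun}
\sum_{N_j-m<i\le N_j}b_i\le\eps_j\,mR^{-j},\qquad0\le m\le R^j .
\end{equation}

Set $N_0=0$. Under $\bP$, let $U_1,U_2,\dots$ be independent blocks, $U_j$ having height $N_j-N_{j-1}$. Let $Z_j$ be the sum of the displacements of $U_1,\dots,U_j$. Let $p_j$ be its law and $H_j$ its entropy. Since $|Z_j|\le CR^j$, and since $Z_j$ contains $j$ independent fair signs,
\begin{equation}\label{spread}
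H_j\le Cj,\qquad\max_zp_j(z)\le j^{-1/2}.
\end{equation}

\medskip
$\bullet$ {\it Information about the endpoint.} Let $q_{j,t}(z)$ be the conditional probability of $Z_j=z$ given the first $t$ steps of $U_j$. This is a martingale in $t$, constant after the block ends. Define
$$\Delta_j=\log\frac{q_{j,\infty}(Z_j)}{p_j(Z_j)}=\log\frac{p_{j-1}(Z_{j-1})}{p_j(Z_j)},\qquad
\Delta_j^*=\sup_t\log\frac{q_{j,t}(Z_j)}{p_j(Z_j)}\ge0 .$$
Then $\bE\Delta_j=H_j-H_{j-1}$ and $\bP(\Delta_j<-s)\le e^{-s}$. Let $\zeta$ be the first time that $q_{j,t}(z)>e^sp_j(z)$. We have
$$\bP(Z_j=z,\ \zeta<\infty,\ \Delta_j\le s-1)\le e^{s-1}p_j(z)\bP(\zeta<\infty)\le e^{-1}\bP(Z_j=z,\ \zeta<\infty).$$
Summing over $z$ gives $\bP(\Delta_j^*>s)\le2\bP(\Delta_j>s-1)$. Hence $\bE\Delta_j^*\le2(H_j-H_{j-1}+2)$, and $\sum_{j\le n}\bE\Delta_j^*\le Cn$ by \eqref{spread}.

For a constant $K$, consider the event
\begin{equation}\label{goodJ}
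\sum_{J-k<j\le J}\Delta_j^*\le Kk\qquad\text{for all }1\le k\le J.
\end{equation}
The indices $J\le n$ at which it fails can be covered, from right to left, by disjoint intervals on which the average of $\Delta^*_j$ exceeds $K$. So there are at most $K^{-1}\sum_{j\le n}\Delta_j^*$ of them. We can therefore fix $K$ such that, for infinitely many $J$, \eqref{goodJ} fails with probability at most $p/4$. From now on $J$ is one of these. Put $\Lambda=C_1e^K$.

Let $U=U_JU_{J-1}\cdots U_1$, so that the longest block comes first. This path ends at $Z=Z_J$, at height $N=N_J$. For any path, let $\tau_k$ be the first time its height is at least $N-N_{J-k}$. For $U$, this is the end of its $k$th block. For a finite path $w$, write
$$\mu(w,z)=\bP(U\text{ begins with }w,\ Z=z),\qquad\mu(w)=\sum_z\mu(w,z).$$
If $w$ ends before $\tau_k$, then \eqref{block}, summed over the possible completions of the first $k$ blocks, gives
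\begin{equation}\label{dens}
\mu(w)\le C_1^kW(w).
\end{equation}
If \eqref{goodJ} holds, $z=Z$, and $w=U[0,t]$ with $\tau_{k-1}\le t<\tau_k$, then
\begin{equation}\label{post}
\mu(w,z)\le e^{Kk}\mu(w)p_J(z).
\end{equation}
Indeed, $\log[\mu(w,Z)/(\mu(w)p_J(Z))]$ is the sum of $\Delta_j$ over the $k-1$ completed blocks, plus a term that is at most $\Delta^*_{J-k+1}$.

\medskip
$\bullet$ {\it Pairs of paths.} Choose $\lambda$ with $\sum_{k\ge1}2\Lambda^ke^{-\lambda k}\le p/4$. Then choose $m_0$ by Lemma \ref{decouple}. Neither depends on $J$.

Let $\chi$ be the exit time from the slab $\Sigma=\{0\le h\le N\}$. For $h(z)=N$, let $\mathcal V_z$ be the set of paths from $z$ that are stopped at $\chi$ and end at negative height. Give the pair $(U,\eta)$, where $\eta\in\mathcal V_Z$, the mass $\bP(U)W(\eta)$. Since
\begin{equation}\label{mass}
p\le\sum_{\eta\in\mathcal V_z}W(\eta)\le1,
\end{equation}
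the total mass is at least $p$.

Let $\sigma$ be the first time that $U$ is within distance $m_0$ of $[\eta]$, and let $w=U[0,\sigma]$. For fixed $\eta$, this is a stopping time. As $\eta$ starts at $Z$ and the last step of $U$ has length one, $\sigma<\tau_J$. Let $k$ be the index with $\tau_{k-1}\le\sigma<\tau_k$. Fix an integer $n_0$. We discard three sets of pairs.

(i) The pairs for which \eqref{post} fails have mass at most $p/4$. For all other pairs, \eqref{dens} gives
\begin{equation}\label{cap}
\mu(w,Z)\le\Lambda^kW(w)p_J(Z).
\end{equation}

(ii) Among the others, consider those with $I([w],[\eta])>k$. Fix $k,z,\eta$, and sum \eqref{cap} over $w$ using Lemma \ref{decouple} with $A=[\eta]$. These pairs have mass at most
$$\sum_k\sum_zp_J(z)\sum_{\eta\in\mathcal V_z}W(\eta)\,2\Lambda^ke^{-\lambda k}\le p/4 .$$

(iii) If $\sigma<n_0$, then $\eta$ visits a site of $\Sigma$ within $Mn_0+m_0$ of the origin. From there one can force an exit from $\Sigma$ at $-e_1$. By \eqref{spread} and translation invariance, these pairs have mass at most
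$$C(n_0)\sum_zp_J(z)P_z(X_\chi=-e_1)\le C(n_0)J^{-1/2}.$$

Let $\mathcal M_k$ be the mass of the remaining pairs with index $k$. We have shown that
\begin{equation}\label{lower}
p/2\le C(n_0)J^{-1/2}+\sum_{k=1}^J\mathcal M_k .
\end{equation}

\medskip
$\bullet$ {\it Passing to a single environment.} Fix $k$. For the walk $X$ under $P_0$, define
$$Y_t(z)=1_{\{t<\tau_k\}}\frac{\mu(X[0,t],z)}{W(X[0,t])},\qquad
S_t=\sum_z\min\Big(\max_{s\le t}Y_s(z),\ \Lambda^kp_J(z)\Big).$$
Each $Y_t(z)$ is a nonnegative $(\cF_t)$-supermartingale with $Y_0(z)=p_J(z)$. By \eqref{dens}, $\sum_zY_t(z)\le C_1^k$. The maximal inequality, integrated over the levels between $p_J(z)$ and $\Lambda^kp_J(z)$, gives
$$E_0(S_\infty-S_t\,|\,\cF_t)\le k\log\Lambda\sum_zY_t(z).$$
Also $S_0=1$ and $S_t-S_{t-1}\le C_1^k$, where $S_{-1}=0$. Hence $E_0S_\infty\le1+k\log\Lambda$ and $E_0(S_\infty-S_{t-1}|\cF_t)\le C_1^k(1+k\log\Lambda)$. From $S_\infty^2\le2\sum_t(S_t-S_{t-1})(S_\infty-S_{t-1})$ we obtain
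\begin{equation}\label{S2}
E_0S_\infty^2\le2C_1^k(1+k\log\Lambda)^2 .
\end{equation}

Next let $\varphi(y)=P_y^\w(h(X_\chi)<0)$. Put $\zeta_1=n_0$ and $\zeta_k=\tau_{k-1}$ for $k\ge2$, and define
$$\Phi=\sup\{\varphi(X_t):\zeta_k\le t<\chi\},\qquad\delta_k=P_0(\zeta_k<\chi,\ h(X_\chi)<0),$$
with $\sup\emptyset=0$. Under $P_0^\w$, the process $\varphi(X_{t\wedge\chi})$ is a martingale in $[0,1]$. The maximal inequality, averaged over $\w$, gives $P_0(\Phi>s)\le\delta_k/s$. So
\begin{equation}\label{Phi2}
E_0\Phi^2\le2\delta_k .
\end{equation}
For $k\ge2$, the event defining $\delta_k$ puts the maximal height before $\tau^-$ in $[N-N_{J-k+1},N]$. By \eqref{sun},
\begin{equation}\label{delta}
\delta_k\le4\eps_JR^{1-k}\quad(k\ge2),\qquad\text{while}\qquad\delta_1\le P_0(n_0<\tau^-<\infty).
\end{equation}

For a pair counted in $\mathcal M_k$, the sets $[w]$ and $[\eta]$ are more than $r$ apart and have interaction at most $k$. By (M), $W(w)W(\eta)\le e^k\E(\pi_w\pi_\eta)$. Therefore
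$$\mathcal M_k=\sum_{z,\eta,w}\mu(w,z)W(\eta)\le e^k\,\E\sum_{z,\eta,w}\pi_\eta\,\pi_w\,\frac{\mu(w,z)}{W(w)},$$
where the sums run over the triples $(z,\eta,w)$ of index $k$ that were not discarded. For fixed $\w,z,\eta$, the sum over $w$ is a $P_0^\w$-expectation of $Y_\sigma(z)$, with $\sigma$ now computed from $X$ and $\eta$. By \eqref{cap}, on the retained triples $Y_\sigma(z)$ is at most the term of $S_\infty$ indexed by $z$. That term does not depend on $\eta$.

It remains to sum $\pi_\eta$, with $\w$, $X$ and $z$ fixed. Each contributing $\eta$ visits a site of $\Sigma$ within $m_0$ of $\{X_t:\zeta_k\le t<\chi\}$, and afterwards leaves $\Sigma$ through the bottom. At such a site, $\varphi\le\kappa^{-dm_0}\Phi$, by forcing inside $\Sigma$. The quenched strong Markov property thus bounds the sum by $\kappa^{-dm_0}\Phi$. With \eqref{S2} and \eqref{Phi2},
$$\mathcal M_k\le e^k\kappa^{-dm_0}E_0(S_\infty\Phi)\le2\kappa^{-dm_0}e^kC_1^{k/2}(1+k\log\Lambda)\sqrt{\delta_k}.$$

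Since $R>100C_1$, these bounds are summable by \eqref{delta}. Now \eqref{lower} becomes
$$p/2\le C(n_0)J^{-1/2}+C\sqrt{P_0(n_0<\tau^-<\infty)}+C\sqrt{\eps_J},$$
with $C$ independent of $n_0$ and $J$. Letting $J\to\infty$ and then $n_0\to\infty$ gives $p=0$, a contradiction.
\end{proof}

\mysection{The law of large numbers.}\label{s:lln}
Let $D(\w)=\sum_xx\pi_{0x}$ be the local drift. Let $\P_n$ be the law of $T^{X_n}\w$ under $P_0$, and $\tilde\P_N=N^{-1}\sum_{n=1}^N\P_n$. Given $\ell$, let $\fS_k=\fS_{\{x\cdot\ell\ge k\}}$. For the statement about invariant measures we use the following result.

\medskip\noindent{\bf Theorem R} (Rassoul-Agha \cite[Theorem 2]{RA1}){\bf.} {\it Let $\P$ be ergodic, let \eqref{ell} hold, and let $P_0(A_\ell)=1$. Suppose that a probability $\P_\infty$ is invariant for the chain $(T^{X_n}\w)$ and absolutely continuous with respect to $\P$ on each $\fS_k$, $k\le0$. Then it is the only such measure, it is ergodic for the chain, and it is equivalent to $\P$ on each $\fS_k$. Moreover $\tilde\P_N\to\P_\infty$ weakly, and $X_n/n\to\int D\,d\P_\infty$, $P_0$-a.s.}

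\medskip
Here is our main theorem.

\begin{theorem}\label{lln}
Let $d\ge1$, and let $\P$ be shift-invariant and satisfy \eqref{ell} and {\rm(M)}. In particular, $\P$ may be any Dobrushin--Shlosman field or finitely dependent field that satisfies \eqref{ell}. Then there is a deterministic $v\in\R^d$ such that
$$P_0\Big(\lim_{n\to\infty}\frac{X_n}n=v\Big)=1 .$$
If $v\ne0$, then $\tilde\P_N$ converges weakly to an ergodic invariant law $\P_\infty$ of the chain $(T^{X_n}\w)$, and $v=\int D\,d\P_\infty$. The measures $\P_\infty$ and $\P$ are equivalent on every half-space $\{x\cdot\ell\ge k\}$ with $\ell\cdot v>0$.
\end{theorem}

\begin{proof}
If $P_0(B_\ell)>0$ for some $\ell$, then $P_0(B_\ell)=1$ by Proposition \ref{cone01}, and Proposition \ref{direction} gives the limit. Otherwise Lemma \ref{zerospeed}, applied to $\pm e_1,\dots,\pm e_d$, gives $X_n/n\to0$.

Suppose that $v\cdot\ell>0$, and use Section \ref{s:cone} for this $\ell$. By \eqref{uv}, $\bar\nu(t_1)<\infty$. Under the tower measure
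$$\hat\nu(E)=\bar\nu(t_1)^{-1}\,\bar\nu\Big(\sum_{n<t_1}1_E(\vartheta^nX)\Big),$$
the increments of $X$ are stationary and ergodic, with mean $v$. For $b>1/(v\cdot\ell)$, call a time $n$ {\it $b$-regular} if
$$(X_n-X_j)\cdot\ell\ge(n-j)/b-b\qquad\text{for all }0\le j\le n.$$
Apply the ergodic theorem to the two-sided extension of $\hat\nu$. It gives numbers $\delta_b$, tending to $0$ as $b\to\infty$, such that $\hat\nu$-a.s.\ $X_n/n\to v$ and the $b$-regular times have lower density at least $1-\delta_b$. This event is invariant, and $\nu\le C\hat\nu$. By Lemma \ref{trivial} it has $P_0$-probability one.

Fix $k\le0$ and an $\fS_k$-measurable $f$ with $0\le f\le1$. Let $w$ be a path of length $n$ whose final time is $b$-regular, and let $y$ be its endpoint. Let $w'$ be $w$ without its last $k_0$ steps, or the trivial path if $n\le k_0$. For a suitable $k_0=k_0(b,k)$,
$$[w']-y\subset\{x:\ x\cdot\ell<k-r,\ x\cdot\ell\le b-|x|/(bM)\}.$$
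The last set has finite interaction with $\{x\cdot\ell\ge k\}$. By (M), $\E(\pi_w\,f\circ T^y)\le C_{b,k}W(w')\E f$. Each $w'$ has boundedly many extensions $w$, so
$$E_0\big(f(T^{X_n}\w);\ n\text{ is $b$-regular}\big)\le C_{b,k}\E f .$$

Let $\P_\infty$ be a weak limit point of $\tilde\P_N$. It is invariant, since $\Omega$ is compact and the chain is Feller. By the last display and Fatou's lemma,
$$\int f\,d\P_\infty\le\delta_b+C_{b,k}\E f$$
for continuous $f$ as above. Approximation in $L^1(\P+\P_\infty)$ extends this to measurable $f$. Letting $b\to\infty$ shows that $\P_\infty\ll\P$ on $\fS_k$. Theorem R gives the remaining assertions.
\end{proof}

\mysection{The directional zero-one law.}\label{s:01}
Proposition \ref{cone01} does not yet cover walks that are transient in direction $\ell$ but leave every cone. For these we use (C) to show that half-spaces are accessible.

\begin{lemma}\label{climb}
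Assume {\rm(C)} and $P_0(A_\ell)>0$. Then $\inf\{\beta(x):x\cdot\ell=1\}=0$. Moreover, the open or closed half-spaces whose inner normal lies in a small enough neighborhood of $\ell$ form an accessible family.
\end{lemma}

\begin{proof}
Call $x\cdot\ell$ the height, and take $e$ as in Section \ref{s:cone}. Fix $\delta\in(0,1)$. For large $n$, put $m=\lceil\delta n\rceil$ and $R=\lceil\kappa^{-3dn}\rceil$. A {\it crossing} from $y$ is a path of at most $R$ steps, stopped on leaving $y+\{-m\le x\cdot\ell<n\}$, that leaves through the top. Call $y$ {\it good} if the quenched probability of a crossing from $y$ is at least $1/(2n)$, and {\it bad} otherwise.

By forcing, the quenched probability of staying in this slab for $R$ steps is at most $1/(2n)$ for large $n$. By ellipticity and ergodicity, $P_0^\w(A_\ell)>0$ a.s. Also $P_0^\w(A_\ell,\ \inf_tX_t\cdot\ell\ge-m)$ increases to $P_0^\w(A_\ell)$. Hence $\P(0\text{ is bad})\to0$ as $n\to\infty$.

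Given $\w$, build an auxiliary path in $R$ rounds, starting from $y_0=0$. If $y_j$ is good, sample a crossing from $y_j$ from the conditioned quenched law. If it is bad, make $dn$ steps $e$. In both cases add $2dm$ steps $e$, and call the endpoint $y_{j+1}$. The whole path has at most $2R^2$ steps, and the construction examines only sites within $3MR^2$ of the origin.

The probability that $y_j=y$, given $\w$, depends only on sites of height at most $y\cdot\ell-2m$. Whether $y$ is bad depends on finitely many sites of height at least $y\cdot\ell-m$. So (C) gives, for large $n$ and all $j<R$,
$$\operatorname{Prob}(y_j\text{ is bad})\le\P(0\text{ is bad})+\delta+CR^{4d}\exp(-\delta e^{\gamma m})\le2\delta .$$
With probability at least $1/2$, at most $4\delta R$ rounds are bad. The quenched probability of such a path is at least
$$\big(\kappa^{2dm}/(2n)\big)^R\kappa^{4\delta dnR}$$
times its auxiliary probability. Put $N=nR$. We conclude that, with $P_0$-probability at least $e^{-C\delta N}$, the walk reaches height $N$ within $N^2$ steps, without going below $-\sqrt N$. Here $C$ does not depend on $\delta$.

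Let $F$ consist of these paths $w^-$, stopped at $T_N$, each followed by $2d\lceil\sqrt N\rceil$ steps $e$. Let $\rho$ be proportional to $W(w^-)$. No path of $F$ is a proper prefix of another. In a concatenation, each part $w^-$ has at most $N^2$ sites and is at distance at least $\sqrt N$ from all the earlier such parts. Its interaction with them is at most $1$ for large $n$. So \eqref{repeat} holds with $\log(1/\alpha)\le C\delta N+C\sqrt N$. The mean endpoint has height at least $N$. This proves the first assertion.

For the second, choose $x$ with $x\cdot\ell=1$ and $\beta(x)\le\gamma/10$. Let
$$K=\{z+sx:\ z\perp\ell,\ |z|\le1+|x|,\ |s|\le1\},$$
and let $K_0$ be the face $s=1$. Then $K$ contains the unit ball, and (a) holds. For $\xi$ close to $\ell$ we have $\xi\cdot y\ge0$ on $K_0$. This gives (b) for half-spaces with inner normal $\xi$.
\end{proof}

\begin{theorem}\label{zeroone}
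Let $d\ge1$, and let $\P$ be shift-invariant and satisfy \eqref{ell}, {\rm(M)} and {\rm(C)}. In particular, $\P$ may be any Dobrushin--Shlosman field or finitely dependent field that satisfies \eqref{ell}. Then $P_0(A_\ell)\in\{0,1\}$ for every unit vector $\ell\in\R^d$.
\end{theorem}

\begin{proof}
For $d=1$, $A_\ell=B_\ell$. Let $d\ge2$, and suppose that $0<P_0(A_\ell)<1$. Put
$$G^\pm=A_{\pm\ell}\cap\{\pm X_n\cdot\ell\ge0\text{ for all }n\}.$$
On $A_\ell$ the minimal height is attained. The quenched Markov property and stationarity therefore give $P_0(G^+)>0$.

\medskip
$\bullet$ {\it Both signs occur.} Apply Lemmas \ref{climb} and \ref{decouple}, with $\lambda=1$, to the half-spaces $\{x\cdot\ell\ge N\}$. Let $\sigma_N$ be the corresponding times and $I_N$ the interactions. At time $\sigma_N$, force the walk into the half-space, and then require the translate of $G^+$. By (M),
$$P_0(A_\ell|\cF_{\sigma_N})\ge\kappa^{dm_0}e^{-I_N}P_0(G^+)\qquad\text{on }\{\sigma_N<\infty\}.$$
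By L\'evy's law, $I_N\to\infty$ a.s.\ on $\{\sup_nX_n\cdot\ell=\infty\}\setminus A_\ell$. Since $E_0e^{I_N}\le2$, this event is null. Now \eqref{sup} gives $P_0(A_{-\ell})=1-P_0(A_\ell)>0$.

Choose $p>0$ with $P_0(G^\pm)\ge2p$. By Proposition \ref{cone01}, $P_0(B_\ell)=P_0(B_{-\ell})=0$.

\medskip
$\bullet$ {\it Leaving a wide cone.} This part follows the splicing idea of \cite[Proposition 3.1]{O1}. Choose $m_0$ in Lemma \ref{decouple}, with $\lambda=1$, to serve for normals near both $\ell$ and $-\ell$. Put $s=2m_0+1$. Let $u_1,\dots,u_{d-1}$ be an orthonormal basis of $\ell^\perp$, and let
$$\Gamma_a=\{x:|x\cdot u_i|\le a\,x\cdot\ell\text{ for all }i\}.$$
Let $f^\pm(a,n)$ be the probability that $G^\pm$ holds and that $\pm X_t\in\Gamma_a-s\ell$ up to and including the first time at which $\pm X_t\cdot\ell\ge n$.

As $a\to\infty$, $f^\pm(a,1)\to P_0(G^\pm)$. For fixed $a$, $f^\pm(a,n)\to0$ as $n\to\infty$, because $P_0(B_{\pm\ell})=0$. So for large $a$ there is a least $n=n(a)\ge2$ at which one of $f^\pm(a,n)$ is less than $p$. By symmetry, we may assume that for arbitrarily large $a$,
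$$f^+(a,n)<p,\qquad f^-(a,n-1)\ge p .$$

The complement of $\Gamma_a-s\ell$ is the union of the $2(d-1)$ half-spaces $H=\{\xi\cdot x>s\}$, where $\xi=\pm u_i/a-\ell$. For one of them, with probability at least $p/(2d)$, $G^+$ holds and the walk enters $H$ by time $T_n$. Let $\sigma$ be the time of Lemma \ref{decouple} for this $H$. For large $a$, with probability at least $p/(4d)$,
$$\sigma<\infty,\qquad0\le X_t\cdot\ell<n+M\ \text{ for }t\le\sigma,\qquad I(\{X_t:t<\sigma\},H)\le\log(8d/p).$$
On this event $\xi\cdot X_\sigma>s-2m_0=1$. Hence $|X_\sigma|>a$ and $\sigma>a/M$.

From $X_\sigma$, force $k_0=4d(s+M)$ steps $-e$. For large $a$, the walk arrives at a site $y$ with $\xi\cdot y>2s$ and $y\cdot\ell<n-1$. Since $\xi\cdot x\le0$ on $\Gamma_a$, we have $y-(\Gamma_a-s\ell)\subset H$. Require the walk to stay in this set until it has descended by $n-1$, which takes it to negative height. The quenched probability of this continuation is $\fS_H$-measurable, and its mean is at least $f^-(a,n-1)\ge p$.

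Let $\tau^-=\inf\{t:X_t\cdot\ell<0\}$. By (M),
$$P_0(a/M<\tau^-<\infty)\ge\frac p{4d}\cdot\kappa^{k_0}\cdot\frac p{8d}\cdot p .$$
The right side does not depend on $a$, and the left side tends to $0$. This is a contradiction.
\end{proof}

\begin{remark}
Theorem \ref{lln} does not decide when $v\ne0$. For Dobrushin--Shlosman fields, Kalikow's condition is sufficient \cite{RA1}. For uniformly elliptic nearest-neighbor walks in i.i.d.\ environments with $d\ge2$, directional transience is sufficient \cite{O3}; we have not proved this for mixing environments. Also, \cite{RA1} allows environments that are finitely dependent only in the direction of the drift. These need not satisfy (M), and we make no claim about them.
\end{remark}

\bigskip
\centerline{APPENDIX}\medskip

We prove Proposition \ref{gibbs} through the following single-site condition. Thus Theorems \ref{lln} and \ref{zeroone} hold for every shift-invariant field that satisfies it and \eqref{ell}, whether or not the field is Markov.

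\medskip\noindent{\bf(S)} There are $C,\gamma,r>0$ with the following property. Let $S,S'\subset\Z^d\setminus\{x\}$ be finite, with $\dist(x,S')>r$. Then a.s.\ the conditional law of $\w_x$ given $\fS_{S\cup S'}$ has a density, relative to its conditional law given $\fS_S$, that differs from $1$ by at most $Ce^{-\gamma\dist(x,S')}$.

\begin{proof}[Proof that \eqref{DS} implies {\rm(S)}]
We may assume that $S\cap S'=\emptyset$. Let $r$ be at least the range of the interaction, and let $\mu_0$ be the reference measure. For a bounded function $f\ge0$ of $\w_x$, put $\tilde f(\w)=Q^\w_{\{x\}}(f)$. It depends only on sites within distance $r$ of $x$. As the interaction is bounded, $C^{-1}\mu_0(f)\le\tilde f\le C\mu_0(f)$.

Let $V$ be a large box around $x$ with $S\cup S'$ removed. Then $Q_V^\w(f)=Q_V^\w(\tilde f)$. Keep $\w$ fixed on $S$, and change it one site at a time on $S'$ and around the box. By \eqref{DS}, $Q_V^\w(\tilde f)$ changes by at most
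$$C\mu_0(f)\Big(\sum_{y\in S'}e^{-g|x-y|}+o(1)\Big),$$
where $o(1)\to0$ as the box grows. Both $\E(f|\fS_{S\cup S'})$ and $\E(f|\fS_S)$ are averages of these values, and $\E(f|\fS_S)\ge C^{-1}\mu_0(f)$. This gives (S) with $\gamma=g/2$.
\end{proof}

\begin{proof}[Proof that {\rm(S)} implies {\rm(M)}]
Increase $r$ so that $Ce^{-\gamma r}\le1/2$. For finite $A$ and $B$, reveal the sites of $A$ one at a time, and apply (S) with $S'=B$. The conditional law of $\w_A$ given $\fS_B$ then has a density, relative to the law of $\w_A$, whose logarithm is at most $2C\sum_{x\in A}e^{-\gamma\dist(x,B)}$ in absolute value. This is (M) for finite sets. The general case follows by martingale convergence.
\end{proof}

\begin{proof}[Proof that {\rm(S)} implies {\rm(C)}]
Let $A,B,F,m$ be as in (C). We first bound the sum of the squared influences of single sites, in the spirit of the tensorization bounds of Peyre \cite{P}. Fix $S\subset A$, and let $\mu=\P(\,\cdot\,|\fS_S)$. For $x\in A\setminus S$, put
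$$u_x=\mu(F|\w_x)-\mu(F),\qquad s_x=\|u_x\|_{L^2(\mu)},\qquad\bar u_x=\mu(u_x|\fS_B).$$
By (S), the joint density of $(\w_x,\w_B)$ under $\mu$, relative to the product of the marginals, is within $Ce^{-\gamma m}$ of $1$. Hence $|u_x|\le Ce^{-\gamma m}$ and $|\bar u_x|\le Ce^{-\gamma m}s_x$.

Suppose that $|x-y|>2r$, and let $B'=\{z\in B:|z-x|\le|x-y|/2\}$. By (S),
$$\|\bar u_x-\mu(u_x|\fS_{B'})\|_{L^2(\mu)}\le Ce^{-\gamma|x-y|/2}s_x,\qquad|\mu(u_y|\fS_{B'})|\le Ce^{-\gamma|x-y|/2}s_y .$$
So $|\mu(\bar u_x\bar u_y)|\le Ce^{-\gamma|x-y|/2}s_xs_y$. This is trivially true for $|x-y|\le2r$ as well. Taking the geometric mean with the bound $Ce^{-2\gamma m}s_xs_y$ gives
$$|\mu(\bar u_x\bar u_y)|\le Ce^{-\gamma m}e^{-\gamma|x-y|/4}s_xs_y .$$
Put $\eta=C'e^{-\gamma m}$, with $C'$ large. Then
$$\sum_xs_x^2=\mu\Big(F\sum_x\bar u_x\Big)\le\Big\|\sum_x\bar u_x\Big\|_{L^2(\mu)}\le\Big(\eta\sum_xs_x^2\Big)^{1/2}.$$
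Thus $\sum_xs_x^2\le\eta$ and $|u_x|\le\eta$, whatever $S$ is.

Now reveal the sites of $A$ in an independent, uniformly random order. The successive conditional expectations of $F$ form a martingale from $\E F$ to $\E(F|\fS_A)$. Its increments are bounded by $\eta$. When $j$ sites remain, the conditional variance of the next increment is at most $\eta/j$. If $\eta\le1$, the inequality $e^z\le1+z+z^2$ for $|z|\le1$ gives
$$\E\exp\Big(\eta^{-1/2}\big(\E(F|\fS_A)-\E F\big)\Big)\le\exp\Big(\sum_{j\le\card(A)}\frac1j\Big)\le3\card(A).$$
For large $m$ we have $\eta^{-1/2}\ge e^{\gamma m/4}$. Markov's inequality gives (C), after increasing $r$ and replacing $\gamma$ by $\gamma/4$. These changes preserve (M).
\end{proof}

\end{document}
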